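\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}
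\DeclareMathOperator{\dist}{dist}

\title[Superrigid hyperfinite factors]{Nonseparable hyperfinite algebras:\\
Superrigidity and embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are W*-superrigid amenable groups. In every uncountable cardinality
$\kappa$ we construct $2^\kappa$ solvable groups of finite exponent, each of
which is determined among all groups by its hyperfinite II$_1$ factor. The
reduced power of a nonabelian finite simple group is W*-superrigid, and so is
the full symmetric group of an infinite set. We also determine when one UHF
algebra embeds unitally into another, solving the two problems posed by Farah
and Katsura. All proofs are in ZFC.
\end{abstract}
\maketitle

\section{Introduction}

By the theorems of Murray--von Neumann (\cite{MvN}) and Connes (\cite{Con}),
all countably infinite amenable groups with infinite nontrivial conjugacy
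classes (ICC) have the same von Neumann algebra. At the other extreme are the
W*-superrigid groups, which can be reconstructed from their von Neumann
algebras. The first examples were found by Ioana, Popa and Vaes (\cite{IPV};
see also \cite{BV} and \cite{CIOS}). In the countable case such a group cannot
be amenable.

Uniqueness of the hyperfinite II$_1$ factor does not survive the passage to
nonseparable preduals. Following early examples of Widom (\cite{Wid}), Farah
and Katsura proved that there are $2^\kappa$ hyperfinite II$_1$ factors in each
uncountable density character $\kappa$ (\cite{FK2}). Suzuki constructed prime
ones (\cite{Suz}), and Farah and Hirshberg showed that consistently there is
one with no outer automorphisms and with trivial fundamental group (\cite{FH}).
These results leave open how much of its defining data a hyperfinite factor
can retain. We show that it can retain all of it.

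Groups are discrete and may have any cardinality. The canonical unitaries of
the group von Neumann algebras $L(G)$ and $L(H)$ are denoted by $u_g$ and
$v_h$, and $L(H)^t$ is the amplification of $L(H)$ by $t>0$.

\begin{definition}\label{D.superrigid}
An infinite ICC group $G$ is \emph{W*-superrigid} if the following holds for
every ICC group $H$, every $t>0$ and every isomorphism
$\theta\colon L(G)\to L(H)^t$. We have $t=1$, and there are an isomorphism
$\varphi\colon G\to H$, a character $\chi\colon G\to\bbT$ and a unitary
$w\in L(H)$ such that
\[
\theta(u_g)=\chi(g)\,w\,v_{\varphi(g)}w^*\qquad\text{for all }g\in G.
\]
\end{definition}

Since $L(H)$ is a factor only if $H$ is ICC, for such $G$ and an arbitrary
group $H$ we have that $L(G)\cong L(H)$ implies $G\cong H$. Our main result is
proved in \S\ref{S.solvable}.

\begin{theorem}\label{T.main}
For every uncountable cardinal $\kappa$ there are $2^\kappa$ pairwise
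nonisomorphic W*-superrigid groups of cardinality $\kappa$ which are solvable
and have finite exponent. Also, every amenable group $\Gamma$ is a retract of a
W*-superrigid amenable group of cardinality $|\Gamma|+\aleph_1$.
\end{theorem}

A solvable group of finite exponent is locally finite. The factors in the first
assertion are therefore generated by directed families of finite-dimensional
subalgebras, and their preduals have density character $\kappa$. In particular
Theorem~\ref{T.main} contains \cite[Theorem~1.3]{FK2}. Neither the range of
cardinalities nor the number of groups can be improved.

Some familiar locally finite groups are superrigid as well. Write $F^{(\bbN)}$
for the group of finitely supported sequences in $F$. A \emph{subquotient} of a
group is a quotient of one of its subgroups.

\begin{theorem}\label{T.power}
Let $F$ be a nonabelian finite simple group. Then $G=F^{\bbN}/F^{(\bbN)}$ is
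W*-superrigid. Moreover, if $H$ is any group and $L(G)$ embeds into
$L(H)\otimes M_d(\bbC)$ for some $d$, unitally or not, then $G$ is a
subquotient of $H$.
\end{theorem}

The source of rigidity is a uniform version of Bergman's property
(Definition~\ref{D.Bergman}), and it is not confined to amenable groups.

\begin{theorem}\label{T.Bergman}
Every infinite ICC group that is uniformly Bergman is W*-superrigid. In
particular, the group $\Sym(S)$ of all permutations of an infinite set $S$ is
W*-superrigid.
\end{theorem}

Our last result is about UHF algebras, that is, tensor products of full matrix
algebras. Farah and Katsura classified them up to isomorphism by
cardinal-valued supernatural numbers (\cite[Proposition~4.2]{FK2}). They asked
whether these numbers also govern embeddings
(\cite[Problems~7.1 and~7.2]{FK2}), and in particular whether
$\bigotimes_{\aleph_1}M_2(\bbC)$ embeds unitally into
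$\bigotimes_{\aleph_0}M_2(\bbC)\otimes\bigotimes_{\aleph_1}M_3(\bbC)$. It does
not.

\begin{theorem}\label{T.UHF}
Let $\kappa_p$ and $\lambda_p$ be cardinals indexed by the primes. Then
$\bigotimes_p\bigotimes_{\kappa_p}M_p(\bbC)$ embeds unitally into
$\bigotimes_p\bigotimes_{\lambda_p}M_p(\bbC)$ if and only if
$\kappa_p\leq\lambda_p$ for all $p$.
\end{theorem}

The proofs of superrigidity use the \emph{height} of an element of $L(H)$, the
largest modulus of its Fourier coefficients. This notion comes from
\cite[Theorem~3.1]{IPV}, which says that two countable ICC groups generating
the same factor are conjugate modulo scalars if the elements of one have
heights bounded below with respect to the other. A version for subgroups is
\cite[Theorem~4.1]{KV}. We need a version that allows amplifications and
unions of subgroups (Theorem~\ref{T.criterion}). Its proof begins with the
averaging argument of \cite{IPV} and then takes a different route, through an
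algebra of compact operators. Heights were recently used in the nonseparable
setting by Ma (\cite{Ma}), to show that tracial ultraproducts do not embed into
group von Neumann algebras.

For countable groups, lower bounds on height are the outcome of a
deformation/rigidity analysis. Here they come from the pigeonhole principle.
Every unitary is close to a finite sum of group elements, and the groups that
we consider cannot be split into countably many pieces all of which generate
slowly. The combinatorics has its origin in the work of Macpherson--Neumann
(\cite{MN}) and Bergman (\cite{Ber}) on symmetric groups, of Koppelberg--Tits
(\cite{KT}) and Cornulier (\cite{Cor}) on powers of finite groups, and of
Corson--Shelah (\cite{CS}), who used strong colourings to build groups with
Bergman's property.

\subsection*{Organization of the paper}
In \S\ref{S.prelim} we fix notation and obtain lower bounds on height from
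Bergman's property. In \S\ref{S.criterion} such bounds are converted into group
isomorphisms, and Theorem~\ref{T.Bergman} follows. Reduced powers are treated
in \S\ref{S.power}, and solvable groups of all uncountable cardinalities in
\S\ref{S.solvable}. The proof of Theorem~\ref{T.UHF} in \S\ref{S.UHF} can be
read on its own. In \S\ref{S.remarks} we give an application to automorphism
groups, a limiting example and some problems. From set theory we need the
pressing down lemma (see \cite{Kun}) and one theorem of Todor\v{c}evi\'c,
stated in \S\ref{S.solvable}.

\section{Preliminaries}\label{S.prelim}

For a subset $X$ of a group, $X^r$ is the set of products of $r$ elements of
$X$. An \emph{exhaustion} of $G$ is an increasing sequence of sets
$X_n=X_n^{-1}$ whose union is $G$.

\begin{definition}\label{D.Bergman}
A subgroup $K$ of $G$ is
\begin{itemize}
\item \emph{relatively ICC} if $\{kgk^{-1}:k\in K\}$ is infinite for every
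$g\in G\setminus\{e\}$;
\item \emph{uniformly Bergman in $G$} if there is $r$ such that for every
exhaustion $(X_n)$ of $G$ we have $K\subseteq X_n^r$ for some $n$.
\end{itemize}
We say that $G$ is uniformly Bergman if it is uniformly Bergman in itself.
\end{definition}

It is essential that $r$ does not depend on the exhaustion (cf.\ \cite{KR}).

\begin{lemma}\label{L.commutators}
For every finite group $F$ there are $c_1,\dots,c_\ell\in F$ such that each
element of $[F,F]$ has the form $[x_1,c_1]\cdots[x_\ell,c_\ell]$ with
$x_j\in F$.
\end{lemma}

\begin{proof}
Each element of $[F,F]$ is a product of at most $|F|$ commutators. Repeat a
list of the elements of $F$ that many times, and put $x_j=e$ in the positions
that are not needed.
\end{proof}

The following notation is used until the end of \S\ref{S.solvable}. Let $H$ be
a group and $d\geq1$. Then $H$ acts freely on $\Omega=H\times\{1,\dots,d\}$ by
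$h(x,j)=(xh^{-1},j)$, and $\Omega_0=\{e\}\times\{1,\dots,d\}$ meets each orbit
once. Let $\rho$ be the associated representation on $\ell^2(\Omega)$ and let
\[
\cN=\rho(H)'=L(H)\otimes M_d(\bbC).
\]
We write $a(\omega,\omega')=\langle a\delta_{\omega'},\delta_\omega\rangle$
for the matrix entries of an operator $a$. On $\cN$ we use the trace
$\tau(a)=\sum_{\omega\in\Omega_0}a(\omega,\omega)$ and the norm
$\|a\|_\tau=\tau(a^*a)^{1/2}$.

An orbit of the diagonal action of $H$ on $\Omega^2$ is a \emph{stripe}, and a
finite union of stripes is a \emph{band}. The matrix of $a\in\cN$ is constant
on each stripe. These constants are the \emph{coefficients} of $a$ with respect
to the elements $v_h\otimes e_{ij}$, and the squares of their moduli add up to
$\|a\|_\tau^2$. The largest of these moduli is the \emph{height} $\hgt(a)$. The
\emph{length} of $a$ is the number of its nonzero coefficients. Length is
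submultiplicative, and the elements of finite length form a weakly dense
*-subalgebra of $\cN$.

Fix a projection $p\in\cN$ with $\tau(p)=t>0$. Put $\cH=p\ell^2(\Omega)$ and
$M=p\cN p$, so that $M=L(H)^t$ when $H$ is ICC. Finally, let $G$ be an infinite
ICC group, let $\theta\colon L(G)\to M$ be a unital *-homomorphism, and put
$\pi(g)=\theta(u_g)$. Since $L(G)$ has a unique tracial state, the elements
$\pi(g)$ are pairwise orthogonal with respect to $\tau$, and
$\|\pi(g)\|_\tau^2=t$. We do not assume that $\theta$ is onto unless we say so.
A set $X\subseteq G$ has \emph{positive height} if
$\inf_{g\in X}\hgt(\pi(g))>0$.

\begin{lemma}\label{L.height}
For every $r$ there is an exhaustion $(X_n)$ of $G$ such that each $X_n^r$ has
positive height. In particular, a subgroup that is uniformly Bergman in $G$ has
positive height.
\end{lemma}

\begin{proof}
Let $X_n$ be the set of all $g$ for which some $a\in\cN$ of length at most $n$
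satisfies $\|a\|\leq1$ and $\|\pi(g)-a\|_\tau\leq\sqrt t/(2r)$. By Kaplansky's
density theorem this is an exhaustion. If $g=g_1\cdots g_r$ with $g_j\in X_n$,
witnessed by $a_j$, then $\|\pi(g)-a_1\cdots a_r\|_\tau\leq\sqrt t/2$, and
$a_1\cdots a_r$ has length at most $n^r$. Hence at most $n^r$ coefficients of
$\pi(g)$ contribute at least $3t/4$ to $\|\pi(g)\|_\tau^2$. This gives
$\hgt(\pi(g))^2\geq 3t/(4n^r)$.
\end{proof}

\section{From heights to isomorphisms}\label{S.criterion}

Let $\cS=\ell^2(\Omega^2)$ be the space of Hilbert--Schmidt operators on
$\ell^2(\Omega)$. The Hilbert--Schmidt and trace norms are $\|\cdot\|_2$ and
$\|\cdot\|_1$, and $\Tr$ is the usual trace. For a band $E$ let $P_E$ be the
projection of $\cS$ onto $\ell^2(E)$. For $T\in\cS$ put
\[
\sigma_h(T)=\rho_hT\rho_h^*\qquad\text{and}\qquad
\alpha_g(T)=\pi(g)T\pi(g)^*.
\]
The operators $P_E$ and $\alpha_g$ commute with all $\sigma_h$. Call a bounded
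subset of $\cS$ \emph{narrow} if for every $\e>0$ there is a band $E$ such that
$\|T-P_ET\|_2<\e$ for all of its elements $T$. For a subgroup $K$ of $G$ let
\[
\cA_K=\{T\in p\cS p:\text{the set }\{\alpha_k(T):k\in K\}\text{ is narrow}\}.
\]

\begin{lemma}\label{L.algebra}
The set $\cA_K$ is a $\|\cdot\|_2$-closed *-algebra, invariant under
$\sigma_h$ for $h\in H$ and under $\alpha_k$ for $k\in K$. If $K$ has positive
height then $\cA_K\neq\{0\}$.
\end{lemma}

\begin{proof}
Transposes and compositions of bands are bands. If $S$ and $T$ are within $\e$
of $P_ES$ and $P_ET$, then
\begin{equation}\label{E.product}
\|ST-(P_ES)(P_ET)\|_1\leq\e(\|S\|_2+\|T\|_2),
\end{equation}
and $(P_ES)(P_ET)$ is supported in $E\circ E$. Hence $\cA_K$ is closed under
products. The rest of the first assertion is clear.

The group $H$ permutes the standard basis of $\cS$ freely. Therefore the von
Neumann algebra $\cR=\sigma(H)'\subseteq B(\cS)$ has the faithful normal
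semifinite trace
\[
\Tr_H(Q)=\sum_{x\in\Omega\times\Omega_0}\langle Q\delta_x,\delta_x\rangle .
\]
Let $\|\cdot\|_H$ be the norm of $L^2(\cR,\Tr_H)$, and let $D\in\cR$ be the
projection onto the diagonal matrices. Then $\Tr_H(D)=d$, and for $k\in K$
\[
\Tr_H(D\alpha_kD\alpha_k^*)=\|D\alpha_kD\|_H^2
=\sum_{\omega\in\Omega_0}\sum_{\omega'\in\Omega}|\pi(k)(\omega',\omega)|^4
\geq\hgt(\pi(k))^4 .
\]
The closed convex hull of $\{\alpha_kD\alpha_k^*:k\in K\}$ in $L^2(\cR,\Tr_H)$
consists of contractions in $\cR$. Let $Q$ be its unique element of least norm.
Then $\alpha_kQ\alpha_k^*=Q$ for all $k\in K$. So $Q$ commutes with $\alpha_k$
and its range lies in $p\cS p$. If $K$ has positive height then
$\Tr_H(DQ)>0$, and hence $T=Q\delta_x\neq0$ for some
$x\in\Omega\times\Omega_0$. For all $k\in K$ we have
\[
\|(1-P_E)\alpha_k(T)\|_2=\|(1-P_E)Q\alpha_k\delta_x\|_2
\leq\|(1-P_E)Q\alpha_k\|_H\leq\|(1-P_E)Q\|_H .
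\]
The right-hand side tends to $0$ as $E$ increases to $\Omega^2$. Thus
$T\in\cA_K$.
\end{proof}

Assume that $K$ has positive height. The closure of $\cA_K$ in the operator
norm is a nonzero C*-algebra of compact operators. It is therefore of the form
\[
\textstyle\bigoplus_{i\in I}\cK(V_i)\otimes1,
\]
where the summands act on pairwise orthogonal nonzero subspaces
$W_i=V_i\otimes\bbC^{m_i}$ of $\cH$. We call the spaces $W_i$ the
\emph{blocks} of $K$. They are permuted by $\rho(H)$ and by $\pi(K)$, and the
two actions on $I$ commute. Being $\|\cdot\|_2$-closed, $\cA_K$ is a dense
ideal of its norm closure. It therefore contains all projections of the
closure, and hence all finite-rank elements of each summand.

\begin{lemma}\label{L.vanish}
Assume $K$ has positive height and $\{kgk^{-1}:k\in K\}$ is infinite. Then
$\Tr(T\pi(g))=0$ for every $T\in\cK(V_i)\otimes1$ of finite rank.
\end{lemma}

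\begin{proof}
We may assume that $T$ is a projection. Fix $\e>0$ and a band $E$ which
witnesses, for this $\e$, that the orbit of $T$ is narrow. Put
$T_k=(P_E\alpha_k(T))^2$. Then $\|T_k\|_1\leq\|T\|_2^2$, and
$\|\alpha_k(T)-T_k\|_1\leq2\e\|T\|_2$ by \eqref{E.product}. Since
$\Tr(T\pi(g))=\Tr(\alpha_k(T)\pi(kgk^{-1}))$, we get
\[
|\Tr(T\pi(g))|\leq2\e\|T\|_2+|\Tr(T_k\pi(kgk^{-1}))|.
\]
The last term does not change if $\pi(kgk^{-1})$ is replaced by its part
supported on the transpose of $E\circ E$. It is therefore at most $\|T\|_2^2$
times the sum of the moduli of finitely many fixed coefficients of
$\pi(kgk^{-1})$. Along a sequence of distinct conjugates the elements
$\pi(kgk^{-1})$ are orthogonal, so each coefficient tends to $0$. As $\e$ was
arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{P.embedding}
If $K\leq G$ is an ICC group of positive height, then a subgroup of finite
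index in $K$ is a subquotient of $H$.
\end{prop}

\begin{proof}
For every $H$-orbit $O\subseteq I$ the projection onto $\bigoplus_{i\in O}W_i$
belongs to $\cN$. These projections are orthogonal and $K$ permutes them,
preserving $\tau$. Hence the stabilizer $K_0\leq K$ of a fixed orbit $O$ has
finite index. Fix $i\in O$ and let $\Sigma\leq H$ be its stabilizer. The group
of $H$-equivariant permutations of $O$ is isomorphic to $N_H(\Sigma)/\Sigma$,
so we obtain a homomorphism from $K_0$ into this group. Let $K_1$ be its
kernel.

For $g\in K_1$ the restriction of $\pi(g)$ to $W_i$ normalizes
$\cK(V_i)\otimes1$. It is thus of the form $U_g\otimes U'_g$ with unitaries
$U_g$ and $U'_g$, and $g\mapsto U'_g$ is a projective representation on
$\bbC^{m_i}$. By Lemma~\ref{L.vanish} we have $\Tr(U'_g)=0$ for $g\neq e$. The
matrices $U'_g$ are therefore pairwise orthogonal, and $|K_1|\leq m_i^2$. A
finite normal subgroup of $K_0$ consists of elements with finite conjugacy
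classes in $K$, so $K_1$ is trivial.
\end{proof}

A \emph{frame} is a set $\cW$ of pairwise orthogonal, nonzero,
finite-dimensional subspaces of $\cH$ which together span a dense subspace and
are permuted transitively by $\rho(H)$. Their common dimension is denoted by
$\dim\cW$. A frame is \emph{$K$-invariant} if $\pi(K)$ permutes its members. We
say that $\cW'$ \emph{refines} $\cW$ if every member of $\cW'$ is contained in
a member of $\cW$. In this case $\dim\cW'\leq\dim\cW$, with equality only if
$\cW'=\cW$.

\begin{prop}\label{P.frame}
Assume $\theta$ is onto and $K$ is relatively ICC and has positive height. Then
the blocks of $K$ form a $K$-invariant frame $\cW_K$, and every $K$-invariant
frame refines $\cW_K$. If $q$ is the projection onto a line contained in a
block, then
\begin{equation}\label{E.line}
\textstyle\sum_{h\in H}\sigma_h(q)=t^{-1}p .
\end{equation}
\end{prop}

\begin{proof}
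Let $T\in\cK(V_i)\otimes1$ have finite rank. By Lemma~\ref{L.vanish} the normal
functional $\Tr(T\,\cdot\,)$ vanishes on all $\pi(g)$ with $g\neq e$. Since
$\theta$ is onto and $T=pTp$, we have $\Tr(Ta)=t^{-1}\Tr(T)\tau(pa)$ for all
$a\in\cN$. Apply this to the $a\in\cN$ whose matrix is the indicator function
of the stripe through $(\omega',\omega)$. The result is
$\sum_h\sigma_h(T)(\omega,\omega')=t^{-1}\Tr(T)\,p(\omega,\omega')$. Therefore
\begin{equation}\label{E.average}
\textstyle\sum_{h\in H}\sigma_h(T)=t^{-1}\Tr(T)\,p .
\end{equation}
The sum converges strongly for positive $T$ by monotonicity, and for all $T$ by
linearity. In particular the $H$-translates of $W_i$ span a dense subspace of
$\cH$, and so $H$ acts transitively on $I$.

Let $f_{ab}$, for $a,b\leq n$, be matrix units in $\cK(V_i)\otimes1$ such that
$f_{11}$ is a minimal projection. Then $\Tr(f_{aa})=m_i$, and for every $h$
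\[
\sum_{a,b}\Tr\big(f_{ba}\,\sigma_h(f_{ab})\big)
=\Big\|\sum_af_{1a}\rho_hf_{a1}\Big\|_2^2\geq0 .
\]
For $h=e$ this is $n^2m_i$, while by \eqref{E.average} the sum over all $h$ is
$nm_i^2/t$. Thus $n\leq m_i/t$. So $V_i$ is finite-dimensional, and the blocks
form a frame.

Now let $\cW$ be any $K$-invariant frame and let $W\in\cW$. The set $C$ of
projections onto lines in $W$ is compact in $\cS$, and therefore
$\bigcup_h\sigma_h(C)$ is narrow. This union contains $\alpha_k(C)$ for every
$k\in K$, so $C\subseteq\cA_K$. A rank-one projection in $\cA_K$ belongs to a
single summand. Hence $W$ is contained in the union of the blocks, and since
these are orthogonal, it is contained in one of them. Taking $\cW=\cW_K$ we see
that \eqref{E.average} applies to $q$, which gives \eqref{E.line}.
\end{proof}

\begin{theorem}\label{T.criterion}
Assume $H$ is ICC and $\theta$ is onto. Assume also that some normal subgroup
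$N$ of $G$ is the union of a directed family of subgroups, each of which is
relatively ICC in $G$ and has positive height. Then $t=1$ and $\theta$ has the
form given in Definition~\ref{D.superrigid}.
\end{theorem}

\begin{proof}
Choose $K$ in the family so that $\cW=\cW_K$ has the least possible dimension.
If $K'\geq K$ is in the family then $\cW_{K'}$ refines $\cW$, and so it equals
$\cW$. Hence $\cW$ is $N$-invariant. For $g\in G$ the frame $\pi(g)\cW$ is also
$N$-invariant, because $N$ is normal. It refines $\cW$ and has the same
dimension. Therefore $\cW$ is $G$-invariant.

Fix $W\in\cW$, and let $\Sigma\leq H$ be its stabilizer. Let $q$ be the
projection onto the line through a unit vector $\xi\in W$. Restricting
\eqref{E.line} to $W$ gives
\begin{equation}\label{E.Sigma}
\textstyle\sum_{h\in\Sigma}\sigma_h(q)=t^{-1}1_W .
\end{equation}
Taking traces we see that $\Sigma$ is finite.

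We claim that $\Sigma$ is trivial. For each $G$-orbit in $\cW$, the projection
onto the closed span of its members commutes with $M$. It therefore lies in the
finite factor $\rho(H)''p$. These projections are pairwise orthogonal and they
are permuted transitively by $\rho(H)$, so there are finitely many of them.
Thus the stabilizer $H_0\leq H$ of the $G$-orbit of $W$ has finite index. For
$h\in H_0$ there is $g\in G$ with $\rho_hW=\pi(g)W$. The stabilizer in $H$ of
the left-hand side is $h\Sigma h^{-1}$, and that of the right-hand side is
$\Sigma$. So $H_0$ normalizes the finite group $\Sigma$. Since $H$ is ICC, the
claim follows.

Now \eqref{E.Sigma} says that $W=\bbC\xi$ and $t=1$. We may therefore assume
that $d=1$ and $p=1$. The vectors $\rho_h\xi$ form an orthonormal basis of
$\ell^2(H)$, and the unitary $w$ defined by $w\rho_h\delta_e=\rho_h\xi$ belongs
to $\rho(H)'=L(H)$. For $g\in G$ the element $w^*\pi(g)w$ of $L(H)$ sends
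$\delta_e$ to a multiple of a basis vector. Hence it equals
$\chi(g)v_{\varphi(g)}$ for some $\chi(g)\in\bbT$ and $\varphi(g)\in H$. Both
$\chi$ and $\varphi$ are homomorphisms, and $\varphi$ is bijective because
$\theta$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Bergman}]
The first assertion follows from Lemma~\ref{L.height} and
Theorem~\ref{T.criterion} with $N=G$. The group $\Sym(S)$ is ICC. By
\cite[Lemmas~3 and~4]{Ber}, for every exhaustion $(X_n)$ of $\Sym(S)$ there are
$n$ and $x\in\Sym(S)$ such that $\Sym(S)=(X_n\cup\{x\})^{17}$. Increasing $n$
we may assume $x\in X_n$. So $\Sym(S)$ is uniformly Bergman.
\end{proof}

\section{Superrigidity of reduced powers of finite groups}\label{S.power}

In this section $F$ is a nonabelian finite simple group and $Z$ is a nonempty
zero-dimensional compact Hausdorff space without isolated points. We assume
that $Z$ has the \emph{countable separation property}: if $A_n$ and $A'_n$ are
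clopen sets such that $A_m\cap A'_n=\emptyset$ for all $m$ and $n$, then some
clopen set contains every $A_n$ and is disjoint from every $A'_n$. The main
example is $Z=\beta\bbN\setminus\bbN$.

Let $G=C(Z,F)$ be the group of locally constant functions from $Z$ to $F$. It
is locally finite, and in the main example it is $F^{\bbN}/F^{(\bbN)}$. For a
clopen set $A$ let $G_A$ be the normal subgroup of functions supported in $A$.
Let $c_A\in G_A$ be the function with the constant value $c$ on $A$. The group
$G$ is ICC. Indeed, if $f$ has the constant value $c\neq e$ on a nonempty
clopen set $A$ and $a\in F$ does not commute with $c$, then the conjugates of
$f$ by $a_{A'}$, for clopen $A'\subseteq A$, are distinct.

Cornulier's theorem on powers of finite groups (\cite{Cor}) does not bound the
exponent $r$ in Definition~\ref{D.Bergman}. Its diagonal argument does give a
local bound, which we then propagate by a zero--one law.

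\begin{lemma}\label{L.diagonal}
If the clopen sets $A_n$, for $n\in\bbN$, are pairwise disjoint, then some
$G_{A_n}$ has positive height.
\end{lemma}

\begin{proof}
Since $F$ is finite, the countable separation property implies that any
sequence of functions $f_n\in C(A_n,F)$ has a common extension in $G$. Let
$c_1,\dots,c_\ell$ be as in Lemma~\ref{L.commutators}, and let $(X_n)$ be given
by Lemma~\ref{L.height} for $r=4\ell$. Suppose that for each $n$ some
$f_n\in C(A_n,F)$ has no extension in $X_n$. Then a common extension of these
functions belongs to no $X_n$, which is absurd.

So there is $n$ such that, with $A=A_n$, every element of $C(A,F)$ has an
extension in $X_n$. Applying Lemma~\ref{L.commutators} pointwise, we can write
every element of $G_A$ as $[x_1,(c_1)_A]\cdots[x_\ell,(c_\ell)_A]$ with
$x_j\in X_n$. Therefore $G_A\subseteq X_m^{4\ell}$ for all large $m$.
\end{proof}

A bounded subset of $\ell^2(\Omega)$ is \emph{sparse} if for every $\e>0$ there
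is $n$ such that each of its elements is within $\e$ of a vector with at most
$n$ nonzero coordinates. A set $X\subseteq G$ is \emph{sparse} if $\pi(X)\xi$
is sparse for every $\xi\in\cH$. Finite sets are sparse, and sparse sets have
positive height.

If $X$ is sparse then so is $\bigcup_{\omega\in\Omega}\pi(X)\delta_\omega$,
because $H$ has finitely many orbits in $\Omega$. Hence $\pi(X)B$ is sparse for
every sparse set $B$ of vectors. It follows that the product of two sparse
subsets of $G$ is sparse.

\begin{lemma}\label{L.zero-one}
If $\theta$ is onto, then every normal subgroup $K$ of positive height is
sparse.
\end{lemma}

\begin{proof}
Let $\cV=\{\xi\in\cH:\pi(K)\xi\text{ is sparse}\}$. This is a closed subspace
invariant under $\rho(H)$. It is also invariant under $\pi(G)$, because
$\pi(K)\pi(g)\xi=\pi(g)\pi(K)\xi$. The projection onto $\cV$ is thus central in
the factor $M$, and it suffices to show that $\cV\neq\{0\}$.

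Fix a projection $q\in\cA_K$ of rank $m\geq1$, and fix $\e>0$. Let $E$ be a
union of $s$ stripes such that $\|\alpha_k(q)-P_E\alpha_k(q)\|_2<\e$ for all
$k\in K$. Given $k\in K$, put $q'=\alpha_k(q)$ and
\[
\beta(\omega)=q'(\omega,\omega)=\textstyle\sum_{\omega'}|q'(\omega,\omega')|^2 .
\]
Then $\sum_\omega\beta(\omega)=m$ and
$|q'(\omega,\omega')|^2\leq\beta(\omega)\beta(\omega')$. The set
$J=\{\omega:\beta(\omega)<\e^2/(sm)\}$ omits at most $sm^2/\e^2$ points of
$\Omega$. For each $\omega'$ at most $s$ points $\omega$ satisfy
$(\omega,\omega')\in E$. Therefore
\[
\sum_{\omega\in J}\beta(\omega)\leq\e^2+
\sum_{\omega\in J,\ (\omega,\omega')\in E}\beta(\omega)\beta(\omega')
\leq2\e^2 .
\]
A unit vector $\xi$ in the range of $q$ satisfies
$|\langle\pi(k)\xi,\delta_\omega\rangle|^2\leq\beta(\omega)$ for all $\omega$.
Since the bounds do not depend on $k$, we have $\xi\in\cV$.
\end{proof}

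\begin{theorem}\label{T.Boolean}
The group $C(Z,F)$ is W*-superrigid.
\end{theorem}

\begin{proof}
Assume $\theta$ is onto. By Theorem~\ref{T.criterion} it suffices to show that
$G$ has positive height. Call a clopen set $A$ \emph{small} if $G_A$ has
positive height. By Lemma~\ref{L.zero-one} this means that $G_A$ is sparse, so
the small sets form an ideal. Suppose that $Z$ is not small.

By Lemma~\ref{L.diagonal} there is no infinite disjoint family of clopen sets
that are not small. Hence some clopen set $A$ is not small and cannot be split
into two clopen sets that are not small. The small subsets of $A$ then form a
maximal ideal. So there is $z\in A$ such that a clopen subset of $A$ is small
if and only if it omits $z$.

If $A'\subseteq A$ is a clopen neighbourhood of $z$, then
$\{f\in G_{A'}:f(z)=e\}$ is normal in $G$ and has finite index in $G_{A'}$. It
is therefore not sparse, and by Lemma~\ref{L.zero-one} it does not have
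positive height. We can thus recursively choose $f_n\in G_A$ with
$\hgt(\pi(f_n))<1/n$ whose supports are pairwise disjoint and omit $z$. Some
clopen $C\subseteq A$ contains the supports of all $f_{2n}$ and is disjoint
from the supports of all $f_{2n+1}$. Then neither $C$ nor $A\setminus C$ is
small, contrary to the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.power}]
The first assertion is Theorem~\ref{T.Boolean} for $Z=\beta\bbN\setminus\bbN$.
For this space $G_A\cong G$ whenever $A\neq\emptyset$. Suppose that $L(G)$
embeds into $\cN$, and let $p$ be the image of the unit. Fix pairwise disjoint
nonempty clopen sets $A_n$. By Lemma~\ref{L.diagonal} and
Proposition~\ref{P.embedding}, some subgroup $G_0$ of finite index in $G$ is
isomorphic to a subquotient of $H$. We may assume that $G_0$ is normal.

The images of the groups $G_{A_n}$ in $G/G_0$ are perfect and commute with each
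other. Two of them coincide, and are therefore trivial. Hence $G_0$ contains a
copy of $G$.
\end{proof}

\begin{cor}
For $n\geq5$ let $R_n=L(\Alt(n)^{\bbN}/\Alt(n)^{(\bbN)})$. The hyperfinite
II$_1$ factor $R_n$ embeds into $R_m$ if and only if $n\leq m$.
\end{cor}

\begin{proof}
Only the direct implication needs a proof. If $R_n$ embeds into $R_m$, then by
Theorem~\ref{T.power} and local finiteness $\Alt(n)$ is a subquotient of a
finite power of $\Alt(m)$. Being simple, it is a subquotient of $\Alt(m)$.
\end{proof}

\section{Superrigid solvable groups in all uncountable cardinalities}
\label{S.solvable}

The groups of \S\ref{S.power} have cardinality at least $2^{\aleph_0}$. To
reach every uncountable cardinal we replace the diagonal argument by the
following theorem of Todor\v{c}evi\'c (\cite{Tod}). There is a function
$c\colon[\omega_1]^2\to\omega_1$ which takes all values on $[U]^2$ for every
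uncountable $U\subseteq\omega_1$.

Let $B$ be the elementary abelian $2$-group with basis $b_\xi$, for
$\xi<\omega_1$, written additively. Let $B_\xi$ be the span of
$\{b_\zeta:\zeta<\xi\}$. Fix an arbitrary group $\Gamma$ and put
\[
Z=\{0,1\}^{\Gamma\times\bbN},\qquad Y=B\times Z,\qquad
\Lambda=B\times\Gamma .
\]
Here $B$ is discrete, and $Z$ has the product topology and need not satisfy the
assumptions of \S\ref{S.power}. The group $\Lambda$ acts on $Y$, with $B$
acting on itself by translation and $\Gamma$ acting on $Z$ by the shift. Let
$P$ be the group of all locally constant functions from $Y$ to $\Sym(4)$. We
work inside $P\rtimes\Lambda$. The two facts about $\Sym(4)$ that we need are
that its commutator subgroup is $\Alt(4)$ and that $\Alt(4)$ has trivial
centralizer.

Let $s$ range over the nonempty finite tuples of distinct elements of $\Gamma$.
Let $L_s$ consist of the compactly supported $f\in P$ such that $f(b,z)$
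depends only on $b$ and on the coordinates $z(\gamma,n)$ with $\gamma$ in $s$.
Let $K_s$ consist of those elements of $L_s$ that take values in $\Alt(4)$. The
groups $K_s$ form a directed family. Their union $N$ is the group of all
compactly supported elements of $P$ with values in $\Alt(4)$, and it is normal
in $P\rtimes\Lambda$.

The group $L_s$ has cardinality $\aleph_1$. If $s$ has length $j$, it is
canonically identified with a group of functions on
$B\times\{0,1\}^{j\times\bbN}$. Enumerate the latter group by $\omega_1$, once
for each $j$ and independently of $\Gamma$. Then $c$ becomes a function
$c_s\colon[\omega_1]^2\to L_s$. For $\xi<\omega_1$ the cosets $B_\xi+b_\eta$,
for $\eta>\xi$, are pairwise disjoint. We can therefore define
$f_{s,\xi}\in P$ by
\[
f_{s,\xi}(b+b_\eta,z)=c_s(\xi,\eta)(b,z)\qquad
(b\in B_\xi,\ \eta>\xi,\ z\in Z),
\]
with the value $e$ at all other points. For $a\in\Sym(4)$ let $a_\xi\in P$ be
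equal to $a$ on $B_\xi\times Z$ and to $e$ elsewhere.

\begin{definition}
Let $G_\Gamma$ be the subgroup of $P\rtimes\Lambda$ generated by $N$, by
$\Lambda$, and by all the elements $f_{s,\xi}$ and $a_\xi$.
\end{definition}

This group has cardinality $|\Gamma|+\aleph_1$, and its isomorphism type
depends only on that of $\Gamma$. It retracts onto $\Gamma$ with kernel
$(G_\Gamma\cap P)\rtimes B$. The kernel is solvable of exponent dividing $24$,
and in particular it is locally finite.

\begin{lemma}\label{L.icc}
Each $K_s$ is relatively ICC in $G_\Gamma$.
\end{lemma}

\begin{proof}
Fix $g=f\lambda\neq e$ with $f\in P$ and $\lambda\in\Lambda$. If
$\lambda\neq e$, choose any $b\in B$ and any $a\in\Alt(4)\setminus\{e\}$. If
$\lambda=e$, choose $b\in B$ and $a\in\Alt(4)$ so that some value of $f$ on
$\{b\}\times Z$ does not commute with $a$. Fix $\gamma$ in $s$. Let
$k_n\in K_s$ be equal to $a$ on $\{b\}\times\{z:z(\gamma,n)=1\}$ and to $e$
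elsewhere. Then
\[
k_ngk_n^{-1}=f_n\lambda,\qquad\text{where}\quad
f_n=k_nf(\lambda k_n\lambda^{-1})^{-1}.
\]

Restrict all functions to $\{b\}\times Z$, where each of them depends on only
finitely many coordinates. For large $n$ the function $f$ does not depend on
the coordinate $(\gamma,n)$. If $\lambda\neq e$ then neither does
$\lambda k_n\lambda^{-1}$, since it is either trivial on $\{b\}\times Z$ or a
function of one coordinate different from $(\gamma,n)$. In both cases the
choice of $a$ ensures that $f_n$ does depend on the coordinate $(\gamma,n)$
for all large $n$. So infinitely many of the $f_n$ are distinct.
\end{proof}

\begin{lemma}\label{L.colouring}
Each $K_s$ is uniformly Bergman in $G_\Gamma$.
\end{lemma}

\begin{proof}
Let $(X_n)$ be an exhaustion of $G_\Gamma$. For some $n$ the set
\[
U=\{\xi<\omega_1:\ b_\xi\in X_n,\ f_{s,\xi}\in X_n,\text{ and }
a_\xi\in X_n\text{ for all }a\in\Sym(4)\}
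\]
is uncountable. Let $l\in L_s$. Its support is contained in $B_\zeta\times Z$
for some $\zeta<\omega_1$. Choose $\xi<\eta$ in $U$ such that $\xi\geq\zeta$
and $c_s(\xi,\eta)=l$. Then $b_\eta f_{s,\xi}b_\eta^{-1}$ agrees with $l$ on
$B_\xi\times Z$, and both $l$ and $a_\xi$ are trivial off this set. Therefore,
for every $a\in\Sym(4)$, the function $y\mapsto[l(y),a]$ is equal to
\[
[\,b_\eta f_{s,\xi}b_\eta^{-1},\,a_\xi\,]\in X_n^8 .
\]

Apply Lemma~\ref{L.commutators} to $\Sym(4)$. Fix one representation of each
element of $\Alt(4)$, taking all $x_j=e$ for the identity. This shows that
every element of $K_s$ is a product of $\ell$ functions of the form
$y\mapsto[l(y),a]$ with $l\in L_s$. Hence $K_s\subseteq X_n^{8\ell}$, and
$\ell$ is an absolute constant.
\end{proof}

\begin{theorem}\label{T.Gamma}
For every group $\Gamma$ the group $G_\Gamma$ is W*-superrigid. If $\Gamma$ and
$\Gamma'$ have no elements of order $2$ or $3$, then
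$L(G_\Gamma)\cong L(G_{\Gamma'})$ if and only if $\Gamma\cong\Gamma'$.
\end{theorem}

\begin{proof}
By Lemma~\ref{L.icc} the group $G_\Gamma$ is ICC. By Lemmas~\ref{L.icc},
\ref{L.colouring} and~\ref{L.height}, the hypothesis of
Theorem~\ref{T.criterion} holds for every isomorphism
$L(G_\Gamma)\to L(H)^t$. This proves the first assertion. If $\Gamma$ has no
elements of order $2$ or $3$, then the kernel of the retraction is
$\{g\in G_\Gamma:g^{24}=e\}$. So $\Gamma$ can be recovered from $G_\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
By Mekler's coding of graphs into groups (\cite{Mek}; see also
\cite[\S A.3]{Hod}), there are $2^\kappa$ pairwise nonisomorphic groups
$\Gamma$ of cardinality $\kappa$ that are nilpotent of class $2$ and have
exponent $5$. The corresponding groups $G_\Gamma$ have cardinality $\kappa$ and
are solvable of exponent dividing $120$. By Theorem~\ref{T.Gamma} they are
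W*-superrigid and pairwise nonisomorphic. For the second assertion, note that
$G_\Gamma$ is an extension of a locally finite group by $\Gamma$. It is
therefore amenable whenever $\Gamma$ is.
\end{proof}

\section{Embeddings of UHF algebras}\label{S.UHF}

In this section $p$ is a prime. A projection in a UHF algebra is equivalent to
one in the tensor product of finitely many of the factors. By comparing traces
we see that if $\lambda_p$ is finite, then
$\bigotimes_q\bigotimes_{\lambda_q}M_q(\bbC)$ contains no unital copy of
$M_{p^{\lambda_p+1}}(\bbC)$. This is the obstruction used by Glimm
(\cite{Gli}). A \emph{slice} of $y\in C\otimes D$ is an element
$(\id\otimes\psi)(y)$ of $C$, where $\psi\in D^*$.

\begin{lemma}\label{L.slice}
Assume $C$ is a unital C*-algebra, $D$ is a UHF algebra without a unital copy
of $M_p(\bbC)$, and $F\subseteq C\otimes D$ is a unital copy of $M_p(\bbC)$.
Then there are $x\in F$ and a slice $a$ of an element of $F$ such that
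$\|x\|=1$ and $\|[a\otimes1,x]\|=1$.
\end{lemma}

\begin{proof}
The slices of elements of $F$ form a self-adjoint set which contains $1$ and is
closed under scalar multiples. If the conclusion fails, then $a\otimes1$
commutes with $F$ for every such slice $a$. Slicing once more, we see that the
slices generate a commutative unital C*-algebra $C_0$.

Let $E_J$ be the trace-preserving conditional expectation of $D$ onto the
product of a finite set $J$ of its tensor factors. For $y\in F$ the elements
$(\id\otimes E_J)(y)$ belong to $C_0\otimes D$ and converge to $y$. Thus
$F\subseteq C_0\otimes D$. A character of $C_0$ now gives a unital
*-homomorphism from $F$ into $D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.UHF}]
The condition is clearly sufficient. Suppose that there is a unital embedding
and that $\kappa_p>\lambda_p$ for some $p$. By the above, $\lambda=\lambda_p$
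is infinite. Let $\kappa=\lambda^+$. The target algebra contains pairwise
commuting unital copies $F_\xi$ of $M_p(\bbC)$, for $\xi<\kappa$. Each $F_\xi$
lies in the product of countably many tensor factors. After discarding the
unused factors we may assume that the target is
$\bigotimes_{\zeta<\kappa}B_\zeta$, where each $B_\zeta$ is $\bbC$ or a matrix
algebra of prime size, and $B_\zeta\not\cong M_p(\bbC)$ for $\zeta\geq\lambda$.
Write $B_{<\xi}=\bigotimes_{\zeta<\xi}B_\zeta$, regarded as a subalgebra of the
target, and define $B_{\geq\xi}$ similarly.

For each limit ordinal $\xi$ with $\lambda\leq\xi<\kappa$, apply
Lemma~\ref{L.slice} to $F_\xi\subseteq B_{<\xi}\otimes B_{\geq\xi}$. We obtain
$x_\xi\in F_\xi$ and a slice $a_\xi\in B_{<\xi}$ of an element of $F_\xi$ such
that $\|x_\xi\|=\|[a_\xi,x_\xi]\|=1$. Choose $\beta(\xi)<\xi$ with
$\dist(a_\xi,B_{<\beta(\xi)})<1/4$. By the pressing down lemma, $\beta(\xi)$
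has a constant value $\beta$ on a stationary set. The density character of
$B_{<\beta}$ is at most $\lambda$. Hence there is an unbounded set
$S\subseteq\kappa$ such that $\|a_\xi-a_\eta\|<1/2$ for all $\xi,\eta\in S$.

Fix $\xi<\eta$ in $S$ such that $F_\xi\subseteq B_{<\eta}$. Since $F_\eta$
commutes with $x_\xi\in B_{<\eta}$, so do the slices in $B_{<\eta}$ of its
elements. In particular $[a_\eta,x_\xi]=0$. Therefore
\[
1=\|[a_\xi,x_\xi]\|=\|[a_\xi-a_\eta,x_\xi]\|\leq2\|a_\xi-a_\eta\|<1,
\]
a contradiction.
\end{proof}

The following answers Problems~7.1 and~7.2 of \cite{FK2}.

\begin{cor}
Let $A=\bigotimes_p\bigotimes_{\kappa_p}M_p(\bbC)$.
\begin{enumerate}
\item The largest cardinal $\mu$ such that $\bigotimes_\mu M_p(\bbC)$ embeds
unitally into $A$ is $\kappa_p$.
\item If $\kappa<\kappa'$, the cardinal $\kappa'$ is infinite, and
$\bigotimes_{\kappa'}M_2(\bbC)$ embeds unitally into
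$\bigotimes_\kappa M_2(\bbC)\otimes A$, then it embeds unitally into $A$.
\item Two UHF algebras that embed unitally into each other are isomorphic.\qed
\end{enumerate}
\end{cor}

If $\kappa'$ in (2) is finite, then $A$ contains a unital copy of
$\bigotimes_{\kappa'-\kappa}M_2(\bbC)$, and no more can be said.

\section{Concluding remarks}\label{S.remarks}

Superrigidity turns questions about the symmetries of a hyperfinite factor into
questions about groups, and in some cases into questions about Boolean
algebras.

\begin{prop}
Let $Z$ and $F$ be as in \S\ref{S.power}, and assume that $F$ has no outer
automorphisms (for example, $F$ is the Mathieu group $M_{11}$). Then
$\Out(L(C(Z,F)))\cong\Homeo(Z)$.
\end{prop}

\begin{proof}
The group $G=C(Z,F)$ is perfect, so by Theorem~\ref{T.Boolean} the natural map
$\Out(G)\to\Out(L(G))$ is onto. To see that it is injective, suppose that an
automorphism $\varphi$ of $G$ is implemented by a unitary of $L(G)$. The moduli
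of the coefficients of this unitary are constant on the orbits of the action
$g\mapsto\varphi(k)gk^{-1}$, so some orbit is finite. For $g$ and $g'$ in this
orbit, $g^{-1}g'$ has a finite conjugacy class. The orbit is thus a single
point, and $\varphi$ is inner.

If $G=G_1\times G_2$, then at each point of $Z$ exactly one of $G_1$ and $G_2$
takes nontrivial values, because $F$ is simple and nonabelian. Hence the direct
factors of $G$ are the groups $G_A$, and we obtain a surjection
$\Out(G)\to\Homeo(Z)$. An automorphism $\varphi$ that preserves every $G_A$
satisfies $\varphi(f)(z)=\varphi_z(f(z))$, where
$\varphi_z(c)=\varphi(c_Z)(z)$. The maps $\varphi_z$ are automorphisms of $F$
and depend on $z$ in a locally constant way. So $\varphi$ is inner.
\end{proof}

In particular, the outer automorphism group of the hyperfinite factor
$L(M_{11}^{\bbN}/M_{11}^{(\bbN)})$ is the automorphism group of
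$\mathcal P(\bbN)/\mathrm{Fin}$. It has cardinality $2^{2^{\aleph_0}}$ under
the Continuum Hypothesis (\cite{Rud}), and it is consistent that it comes
entirely from bijections between cofinite subsets of $\bbN$ (\cite{She}).

Uncountability alone does not produce rigidity. Let $G$ be the group of
finitely supported permutations of an uncountable set, and fix pairwise
disjoint infinite subsets $S_n$ of this set. Choose a unital copy $D_n$ of
$M_2(\bbC)$ in the factor generated by the elements of $G$ supported in $S_n$.
Every $u_g$ commutes with all but finitely many $D_n$. Hence the separable
hyperfinite factor generated by the $D_n$ is a tensor factor of $L(G)$, and
$L(G)\cong L(G\times\Gamma)$ for every countable amenable ICC group $\Gamma$.
In contrast with Theorem~\ref{T.Bergman}, $G$ is not W*-superrigid.

We do not know whether the uniformity in Definition~\ref{D.Bergman} can be
dropped.

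\begin{problem}
Assume $G$ is an infinite ICC group and for every exhaustion $(X_n)$ of $G$
there are $n$ and $r$ such that $G=X_n^r$. Is $G$ W*-superrigid?
\end{problem}

For abelian $\Gamma$ the group $G_\Gamma$ has derived length at most $4$.

\begin{problem}
Is there a W*-superrigid metabelian group?
\end{problem}

The group C*-algebras of our locally finite groups are AF. An isomorphism of
reduced group C*-algebras that preserves the canonical traces extends to the
von Neumann algebras, so our results apply to it. We do not know whether the
traces can be ignored.

\begin{problem}
Let $G=\Alt(5)^{\bbN}/\Alt(5)^{(\bbN)}$. Does $C^*(G)\cong C^*_r(H)$ imply
$G\cong H$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BV} M.~Berbec and S.~Vaes, \emph{W*-superrigidity for group von
Neumann algebras of left-right wreath products}, Proc. London Math. Soc.
\textbf{108} (2014), 1116--1152.

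\bibitem{Ber} G.M. Bergman, \emph{Generating infinite symmetric groups}, Bull.
London Math. Soc. \textbf{38} (2006), 429--440.

\bibitem{CIOS} I.~Chifan, A.~Ioana, D.~Osin, and B.~Sun, \emph{Wreath-like
products of groups and their von Neumann algebras I: W*-superrigidity}, Ann. of
Math. \textbf{198} (2023), 1261--1303.

\bibitem{Con} A.~Connes, \emph{Classification of injective factors}, Ann. of
Math. \textbf{104} (1976), 73--115.

\bibitem{Cor} Y.~de Cornulier, \emph{Strongly bounded groups and infinite
powers of finite groups}, Comm. Algebra \textbf{34} (2006), 2337--2345.

\bibitem{CS} S.M. Corson and S.~Shelah, \emph{Strongly bounded groups of
various cardinalities}, arXiv:1906.10481.

\bibitem{FH} I.~Farah and I.~Hirshberg, \emph{A rigid hyperfinite type II$_1$
factor}, arXiv:1912.12727.

\bibitem{FK2} I.~Farah and T.~Katsura, \emph{Nonseparable UHF algebras II:
Classification}, Math. Scand. \textbf{117} (2015), 105--125. Numbering refers
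to arXiv:1301.6152.

\bibitem{Gli} J.G. Glimm, \emph{On a certain class of operator algebras},
Trans. Amer. Math. Soc. \textbf{95} (1960), 318--340.

\bibitem{Hod} W.~Hodges, \emph{Model theory}, Cambridge University Press, 1993.

\bibitem{IPV} A.~Ioana, S.~Popa, and S.~Vaes, \emph{A class of superrigid group
von Neumann algebras}, Ann. of Math. \textbf{178} (2013), 231--286.

\bibitem{KR} A.S. Kechris and C.~Rosendal, \emph{Turbulence, amalgamation, and
generic automorphisms of homogeneous structures}, Proc. London Math. Soc.
\textbf{94} (2007), 302--350.

\bibitem{KT} S.~Koppelberg and J.~Tits, \emph{Une propri\'et\'e des produits
directs infinis de groupes finis isomorphes}, C. R. Acad. Sci. Paris S\'er. A
\textbf{279} (1974), 583--585.

\bibitem{KV} A.S. Krogager and S.~Vaes, \emph{A class of II$_1$ factors with
exactly two group measure space decompositions}, J. Math. Pures Appl.
\textbf{108} (2017), 88--110.

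\bibitem{Kun} K.~Kunen, \emph{Set theory: An introduction to independence
proofs}, North-Holland, 1980.

\bibitem{Ma} M.~Ma, \emph{Embeddings of ultraproducts into group von Neumann
algebras}, arXiv:2611.04926.

\bibitem{MN} H.D. Macpherson and P.M. Neumann, \emph{Subgroups of infinite
symmetric groups}, J. London Math. Soc. \textbf{42} (1990), 64--84.

\bibitem{Mek} A.H. Mekler, \emph{Stability of nilpotent groups of class 2 and
prime exponent}, J. Symbolic Logic \textbf{46} (1981), 781--788.

\bibitem{MvN} F.J. Murray and J.~von Neumann, \emph{On rings of operators IV},
Ann. of Math. \textbf{44} (1943), 716--808.

\bibitem{Rud} W.~Rudin, \emph{Homogeneity problems in the theory of \v{C}ech
compactifications}, Duke Math. J. \textbf{23} (1956), 409--419.

\bibitem{She} S.~Shelah, \emph{Proper forcing}, Lecture Notes in Mathematics,
vol. 940, Springer, 1982.

\bibitem{Suz} Y.~Suzuki, \emph{Rigid sides of approximately finite dimensional
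simple operator algebras in non-separable category}, arXiv:1809.08810.

\bibitem{Tod} S.~Todor\v{c}evi\'c, \emph{Partitioning pairs of countable
ordinals}, Acta Math. \textbf{159} (1987), 261--294.

\bibitem{Wid} H.~Widom, \emph{Nonisomorphic approximately finite factors},
Proc. Amer. Math. Soc. \textbf{8} (1957), 537--540.

\end{thebibliography}
\end{document}
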